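\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cum}{\operatorname{Cum}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sm}{\mathsf m}
\newcommand{\sT}{\mathsf T}
\newcommand{\br}[1]{\langle #1\rangle}
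\newcommand{\negl}{\mathrm{negl}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Topological expansion and mass gap for the matrix-valued $\Phi^4$ field in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional Euclidean $\Phi^4$ field with values in real symmetric, complex Hermitian or quaternionic Hermitian matrices of size $n$. For 't~Hooft coupling below an absolute constant, we prove that it has a mass gap independent of $n$ and that its correlations expand to all orders in $1/n$. The coefficients are the convergent sums of renormalized ribbon graphs of given genus, and the remainder at order $h$ is at most $C\,h!\,n^{-h}$. The estimates hold in infinite volume, uniformly in the lattice spacing, and pass to every continuum limit. In particular, as $n\to\infty$ the field converges to an interacting Euclidean invariant master field.
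\end{abstract}

\maketitle

\section{Introduction}

The Feynman graphs of a field of $n\times n$ matrices are ribbon graphs. As 't~Hooft observed \cite{tH74}, the power of $n$ carried by such a graph is the Euler characteristic of a surface; see also \cite{BIPZ78}. For a matrix-valued Gaussian free field (GFF), this topological expansion is a finite sum. Lupu \cite{Lu19} showed that it persists in the random walk representation of Symanzik \cite{Sy69} and of Brydges, Fröhlich and Spencer \cite{BFS82}, each ribbon edge carrying a path. For an interacting field the expansion is a rearrangement of a divergent series, and one has to prove that it describes the field.

In this paper we do so for the $\Phi^4$ field on $\R^3$, whose formal density is
\[
\exp\Big(-n\int_{\R^3}\Tr\Big(\frac12(\nabla\Phi)^2+\frac12\Phi^2+\frac\lambda4\Phi^4\Big)dx+\text{divergent mass counterterms}\Big).
\]
Let $\lambda\le\lambda_0$, an absolute constant, and let $O_1,\dots,O_m$ be normalized traces of products of smeared fields. We show that their joint cumulant satisfies, for all $n\ge1$ and $\bar h\ge0$,
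\[
\Big|n^{2m-2}\Cum(O_1,\dots,O_m)-\sum_{h<\bar h}n^{-h}\cW_h(\lambda)\Big|\le C\,\bar h!\,n^{-\bar h}.
\]
Here $\cW_h(\lambda)$ is the sum of the renormalized connected ribbon graphs of Euler characteristic $2-h$. We also show that the Hamiltonian has a spectral gap bounded below independently of $n$.

For matrix integrals, the expansion has been justified in \cite{EM03,GMS06,MS06}, and bounds uniform in $n$ were obtained by constructive methods in \cite{Ri07,GK15}. Lattice gauge theories at large $n$ are treated in \cite{Ch19,SZZ23}, at strong coupling and fixed lattice spacing. In the continuum, the convergence of planar series goes back to \cite{tH82}, but it gives no information on the measure at finite $n$. The scalar $\Phi^4_3$ field was constructed, with a mass gap at small coupling, in \cite{GJ73,FO76,MaSe76,BFS83}; see also \cite{DHYZ25}. These constructions do not give uniformity in the number of components. For vector-valued fields the large $n$ limit is understood in several regimes \cite{SZZ22,DS26}, and it is Gaussian. Closest to our subject, Chandra, Hairer and Peev \cite{CHP25} solve the $\Phi^4_3$ equation driven by a free noise, which formally corresponds to $n=\infty$, locally in time on a torus. We know of no earlier derivation of the planar limit from a matrix field in three continuous dimensions.

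There are three obstacles. The counterterms make the action non-convex, by an amount that diverges with the cutoff. The interaction has size $n^2$, whereas bounds on the operator norm of a Gaussian matrix fail with probability $e^{-cn}$, so they cannot be transferred from the GFF. Finally, the renormalized map $M\mapsto\Phi M\Phi$ behaves badly in operator norm, a difficulty stressed in \cite{CHP25}.

We write the measure through the Boué--Dupuis formula, as Barashkov and Gubinelli did for the scalar field \cite{BG20}. We build a drift by a forward-backward equation along the scales, of the type introduced in \cite{DFG22,GM24}. Conditional expectations average out the high frequencies, so this equation can be solved in operator norm, holomorphically in $\lambda$. The main step, Proposition~\ref{PropConvex}, shows that the non-convex variational functional grows quadratically around this drift in \emph{every} direction, up to an error exponentially small in $n$. This determines the measure in total variation on tori whose side is exponential in $n$. We pass to infinite volume by the doubling criterion found in \cite{OAI26} for spin chains and extended to higher dimensions in \cite{Gr26}. The expansion in $1/n$ then follows from holomorphy and polynomial interpolation.

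\section{Preliminaries}

Constants implicit in $\lesssim$, and the constants $c,C>0$, are absolute unless a dependence is indicated.

\subsection{Gaussian matrices and ribbon graphs}

For $\beta=1,2,4$, let $E_{\beta,n}$ be the space of real symmetric, complex Hermitian, respectively quaternionic Hermitian $n\times n$ matrices. We identify a quaternionic matrix with its complex representation of size $2n$. The trace $\tr$ is normalized by $\tr I=1$. We write $|M|$ for the operator norm and $|M|_p=(\tr (M^*M)^{p/2})^{1/p}$. These norms satisfy Hölder's inequality.

Let $X,X_1,X_2,\dots$ be independent elements of $E_{\beta,n}$ with density proportional to $e^{-n^2\tr(X^2)/2}$. Then, for $M,M'\in E_{\beta,n}$ and $p\ge1$,
\begin{equation}\label{EqX}
n^2\,\E[\tr(MX)\tr(M'X)]=\tr(MM'),\qquad \E[|X|^p]^{1/p}\lesssim1+\sqrt{p/n};
\end{equation}
for the second bound see \cite[Section 4.4]{Ve18}. Let $\{M,M',M''\}$ be the average of the six products of $M,M',M''$. The form $\tr(\{M,M',M''\}M''')$ is symmetric in its four arguments. Set
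\[
\fa M=3\,\E\{X,X,M\},\qquad \fb M=6\,\E\{X_1,X_2,\{X_1,X_2,M\}\}.
\]
The linear maps $\fa,\fb$ are symmetric for $\tr(MM')$, and bounded in each norm $|\cdot|_p$ uniformly in $n$. For instance, if $\beta=2$ then $\fa M=2M+\tr(M)I$ and $\fb M=(1+3n^{-2})M+2\tr(M)I$.

Given $\nu=(\nu_1,\dots,\nu_m)$ with $|\nu|=\sum\nu_l$, take $m$ vertices with $\nu_1,\dots,\nu_m$ cyclically ordered ribbon half-edges, labelled from $1$ to $|\nu|$. Let $\mathcal R_\nu$ be the set of ways to pair the half-edges and to glue each pair straight or with a twist. Filling the boundary cycles of $\rho\in\mathcal R_\nu$ with disks gives a surface, of Euler characteristic $\chi(\rho)$. The weight of $\rho$ is
\[
w_1(\rho)=2^{-|\nu|/2},\qquad w_2(\rho)=\1_{\{\rho\text{ has no twisted edge}\}},\qquad w_4(\rho)=(-2)^{\chi(\rho)}2^{|\nu|/2-2m}.
\]
Let $Z$ be a matrix-valued GFF with Green's function $\mathcal C$, normalized so that $Z(x)$ has the law of $\mathcal C(x,x)^{1/2}X$. Wick's formula reads
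\begin{equation}\label{EqWick}
\E\prod_{l=1}^m n^2\tr\Big(\prod_{i=\nu_1+\dots+\nu_{l-1}+1}^{\nu_1+\dots+\nu_l}Z(x_i)\Big)=\sum_{\rho\in\mathcal R_\nu}w_\beta(\rho)\,n^{\chi(\rho)}\prod_{\{i,i'\}\text{ edge of }\rho}\mathcal C(x_i,x_{i'}).
\end{equation}
This is \cite[Theorem 3.1]{Lu19} with $F=1$; see \cite{BIPZ78,MW03} for one matrix.

\subsection{Random walk kernels and scales}

The lattice spacing is $\eps\in\{1,\frac12,\frac14,\dots\}$. On $\eps\Z^3$ we write $\int dx=\eps^3\sum_x$ and $\delta=\eps^{-3}\1_{\{0\}}$. We denote by $|x|$ the sup norm, by $\nabla_i$ the forward difference quotients and by $\Delta$ the lattice Laplacian. Let $P_t$ be the kernel of $e^{-t(1-\Delta)}$, and set
\[
G=\int_0^\infty P_t\,dt,\qquad b=\int G(y)^3dy .
\]
As $\eps\to0$, $G(0)$ diverges like $\eps^{-1}$ and $b$ like $|\log\eps|$. We identify a kernel with the associated convolution operator. For a momentum scale $s$, put $\br s=1+s$ and
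\[
\dot G_s=2s^{-3}P_{1/s^2},\qquad G_s=\int_0^s\dot G_r\,dr,\qquad G^s=G-G_s,\qquad J_s=(2s^{-3})^{1/2}P_{1/(2s^2)},
\]
so that $J_sJ_s=\dot G_s$. For a scalar or matrix-valued function $\varphi$, let
\[
|\varphi|_s(x)=|\varphi(x)|+\br s^{-1}\sum_{i=1}^3|\nabla_i\varphi(x)|,\qquad \|\varphi\|_s=\sup_x|\varphi|_s(x).
\]
We use the submultiplicative weight $\varpi_s(y)=(e^a\br s)^{|y|/2}$, where $a>0$ is a small absolute constant.

\begin{lemma}\label{LemKernels}
For $s\ge0$, $0<t\le s^{-2}$ and $i\in\{0,1\}$,
\begin{equation}\label{EqHeat}
\begin{gathered}
\int\varpi_s^2|\nabla^iP_t|\lesssim t^{-i/2}e^{-t/2},\qquad \sup\varpi_s^2|\nabla^iP_t|\lesssim t^{-(3+i)/2}e^{-t/2},\\
\int\varpi_s^2|y|P_t\lesssim t^{1/2}e^{-t/2}.
\end{gathered}
\end{equation}
Consequently,
\begin{gather}
\int\varpi_s^2|J_s|_s\lesssim\br s^{-3/2},\quad \sup\varpi_s^2|J_s|_s\lesssim\br s^{3/2},\quad \int\varpi_s^2|\dot G_s|_s\lesssim\br s^{-3},\quad\sup\varpi_s^2|\dot G_s|_s\lesssim1,\label{EqJ}\\
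\int\varpi_s^2G^s\lesssim\br s^{-2},\qquad\int\varpi_s^2(G^s)^2\lesssim\br s^{-1},\qquad\int\varpi_s^2|y|(G^s)^3\lesssim\br s^{-1},\label{EqG}
\end{gather}
and moreover $G_s(0)\lesssim\br s$ and $0\le b-\int(G^s)^3\lesssim\log\br s$.
\end{lemma}

\begin{proof}
We have $\eps^3P_t(x)=e^{-t}\,\mathbb P(\xi=x)$, where $\xi_i=\eps(\mathsf N_i^+-\mathsf N_i^-)$ and the $\mathsf N_i^\pm$ are independent Poisson variables of mean $T=t/\eps^2$. Since $\eps\le1$, $\E e^{\theta\xi_i}\le\exp(2t(\cosh\theta-1))$. Take $\theta=\pm(2a+2\log\br s)$. The exponent is bounded if $s\ge1$, and is at most $Ca^2t+C$ if $s\le1$. So $\E\varpi_s(\xi)^4\lesssim e^t$ for $a$ small. Further, $\E|\xi|^2\le6t$ and
\[
\eps^3\nabla_iP_t(x)=e^{-t}\eps^{-1}\,\E[\1_{\{\xi=x\}}(\mathsf N_i^--T)/T].
\]
The Cauchy--Schwarz inequality gives the integral bounds in \eqref{EqHeat}. The Fourier transform gives $\sup P_t\lesssim t^{-3/2}e^{-t}$. The weighted sup bounds follow from $\varpi_s^2P_t\le\int\varpi_s^4P_{t/2}^2$ and $\nabla P_t=\nabla P_{t/2}*P_{t/2}$.

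Now \eqref{EqJ} is immediate. For \eqref{EqG}, apply Minkowski's inequality to $G^s=\int_0^{1/s^2}P_t\,dt$, using
\[
\|\varpi_sP_t\|_{L^2}\lesssim t^{-3/4}e^{-t/2},\qquad \|(\varpi_s^2|y|)^{1/3}P_t\|_{L^3}\lesssim t^{-5/6}e^{-t/2}.
\]
Finally, $\partial_sG_s(0)\lesssim1$ and $-\partial_s\int(G^s)^3=3\int(G^s)^2\dot G_s\lesssim\br s^{-1}$.
\end{proof}

\subsection{The Boué--Dupuis formula}

Let $L\ge128$ be a power of two and $\Lambda=\eps\Z^3/L\Z^3$. Fields on $\Lambda$ are seen as periodic fields on $\eps\Z^3$, so that the kernels above act on them. We put
\[
(\varphi,\psi)=\int_\Lambda\tr(\varphi\psi),\qquad\|\varphi\|_{L^p}^p=\int_\Lambda|\varphi(x)|_p^p\,dx.
\]
Let $(B_s)_{s\ge0}$ be a standard Brownian motion in the Euclidean space $(E_{\beta,n})^\Lambda$, and $\E_s$ the conditional expectation given its past. Set
\[
Z_s=\frac1n\int_0^sJ_r\,dB_r,\qquad I_s(u)=\int_0^sJ_ru_r\,dr.
\]
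Then $Z_\infty$ is the GFF with density proportional to $\exp(-n^2(\varphi,(1-\Delta)\varphi)/2)$. A \emph{drift} is a progressively measurable process $u$ such that $\int_0^\infty\|u_s\|_{L^2}^2ds$ has finite moments of all orders. Given a polynomial $V$ on $(E_{\beta,n})^\Lambda$ that is bounded below, let $\mu$ be the law of $Z_\infty$ tilted by $e^{-n^2V}$, and let
\[
\cF(u)=\E\Big[V(Z_\infty+I_\infty(u))+\frac12\int_0^\infty\|u_s\|_{L^2}^2ds\Big],\qquad\cF_*=-n^{-2}\log\E e^{-n^2V(Z_\infty)}.
\]

\begin{thm}[\cite{BD98,Le13,Us14}]\label{ThmBD}
We have $\cF_*=\inf_u\cF(u)$. For every drift $u$, the entropy of the law of $Z_\infty+I_\infty(u)$ relative to $\mu$ is at most $n^2(\cF(u)-\cF_*)$.
\end{thm}

Our moment condition does not change the infimum. Indeed, the minimizer is Föllmer's drift $u_s=-J_s\E_s[\nabla V(\Phi)]$, where $\Phi=Z_\infty+I_\infty(u)$ has law $\mu$, and it satisfies this condition; see \cite[Section 4]{BBD24}.

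\section{Main statements}

\subsection{The renormalized field and its mass gap}

For $\lambda\ge0$, the renormalized interaction is
\begin{equation}\label{EqV}
V(\varphi)=\int_\Lambda\Big(\frac\lambda4\tr(\varphi^4)-\frac\lambda2G(0)\tr(\varphi\,\fa\varphi)+\frac{\lambda^2}2b\tr(\varphi\,\fb\varphi)\Big)dx.
\end{equation}
For $n=1$ one has $\fa=3$ and $\fb=6$, and these are the usual counterterms. We denote by $\br\cdot_L$ the probability measure
\begin{equation}\label{EqMeasure}
\frac1{\cZ_L}\exp\Big(-\frac{n^2}2(\varphi,(1-\Delta)\varphi)-n^2V(\varphi)\Big)\prod_{x\in\Lambda}d\varphi(x),
\end{equation}
and by $\Phi$ the field under this measure. For a real test function $f$, $\Phi(f)=\int f(x)\Phi(x)dx$.

\begin{thm}\label{ThmGap}
There are absolute constants $\lambda_0,\sm>0$ such that the following holds for all $\beta\in\{1,2,4\}$, $n\ge1$, $\eps$ and $\lambda\in[0,\lambda_0]$.
\begin{enumerate}
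\item As $L\to\infty$ through powers of two, $\br\cdot_L$ converges, in total variation on each finite set of sites, to a measure $\br\cdot$.
\item Let $\ell\in\eps\N$, and let $O,O'$ be square integrable functions of the field in the half-spaces $\{x_1\le0\}$, respectively $\{x_1\ge\ell\}$. Then, under $\br\cdot$,
\begin{equation}\label{EqGap}
|\Cov(O,O')|\le e^{-\sm\ell}\Var(O)^{1/2}\Var(O')^{1/2}.
\end{equation}
\item For fixed $n$ and $\lambda$, the measures $\br\cdot$ are tight in $\mathcal S'(\R^3;E_{\beta,n})$ as $\eps\to0$, with all moments bounded. Every limit point is translation invariant, is reflection positive with respect to the coordinate planes, and satisfies \eqref{EqGap} for the corresponding open half-spaces.
\end{enumerate}
\end{thm}

We call these limit points \emph{continuum limits}. The observables in \eqref{EqGap} need not be invariant under conjugation. So the gap holds on the whole Hilbert space, and not only among singlets.

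\subsection{Topological expansion}

Fix $\nu=(\nu_1,\dots,\nu_m)$ with $|\nu|$ even, and real functions $f_1,\dots,f_{|\nu|}\in C_c^\infty(\R^3)$. Set
\[
O_l=\tr\Big(\prod_{i=\nu_1+\dots+\nu_{l-1}+1}^{\nu_1+\dots+\nu_l}\Phi(f_i)\Big),\qquad l=1,\dots,m.
\]
The notation $C_O$ stands for constants depending only on $\nu$ and the $f_i$. Let $\mathcal R^c_{\nu,k}$ be the set of connected elements of $\mathcal R_{(\nu,4,\dots,4)}$, with $k$ additional vertices of degree four, called \emph{internal}.

The amplitude $\cA_\eps(\rho)$ of $\rho\in\mathcal R^c_{\nu,k}$ is defined as follows. The half-edge $i\le|\nu|$ carries a point of $\eps\Z^3$, integrated against $f_i$. Each internal vertex carries a point, integrated over $\eps\Z^3$. Each edge contributes $G(x-y)$, where $x,y$ are the points at its two ends. Two rules implement the renormalization.
\begin{itemize}
\item If an edge joins an internal vertex to itself, then $\cA_\eps(\rho)=0$.
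\item If two internal vertices are joined by three edges, their factor $G^3$ is replaced by $G^3-b\delta$.
\end{itemize}
As $\eps\to0$, $\cA_\eps(\rho)$ converges to a limit $\cA_0(\rho)$, invariant under Euclidean motions of the test functions; see Appendix B. For $h\ge0$, and $\eps=0$ included, let
\begin{equation}\label{EqW}
\cW_{h,\eps}(\lambda)=\sum_{k\ge0}c_{k,h}\lambda^k,\qquad c_{k,h}=\frac{(-1)^k}{4^kk!}\sum_{\substack{\rho\in\mathcal R^c_{\nu,k}\\ \chi(\rho)=2-h}}w_\beta(\rho)\cA_\eps(\rho).
\end{equation}
For $\beta=2$, only $h=2g$ contributes, $g$ being the genus.

\begin{thm}\label{ThmTopo}
The absolute constant $\lambda_0$ can be chosen so that, for all $\beta$, $\eps$ and $h$, the series \eqref{EqW} converges for $|\lambda|\le\lambda_0$ and is bounded by $C_O\,h!$. For all $\lambda\in[0,\lambda_0]$, $n\ge1$ and $\bar h\ge0$, the joint cumulant under $\br\cdot$ satisfies
\begin{equation}\label{EqTopo}
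\Big|n^{2m-2}\Cum(O_1,\dots,O_m)-\sum_{h<\bar h}n^{-h}\,\cW_{h,\eps}(\lambda)\Big|\le C_O\,\bar h!\,n^{-\bar h}.
\end{equation}
The same inequality holds for every continuum limit, with $\eps=0$.
\end{thm}

\begin{cor}\label{CorMaster}
Let $\lambda\in[0,\lambda_0]$, and choose a continuum limit for each $n$. As $n\to\infty$, $\tr(\Phi(f_1)\cdots\Phi(f_q))$ converges in probability to the sum $\tau(f_1,\dots,f_q)$ of the planar graphs. The tracial state $\tau$ is Euclidean invariant, and each smeared field is a bounded operator in its GNS representation. Moreover,
\[
\tau(f,f,f,f)-2\tau(f,f)^2=-(\beta/2)^3\lambda\int_{\R^3}\big((1-\Delta)^{-1}f\big)^4+O(\lambda^2),
\]
so that the limit is not a free (semicircular) field for small $\lambda>0$.
\end{cor}

\begin{rem}
We do not prove that the continuum limit at fixed $n$ is unique or rotation invariant. By \eqref{EqTopo} with $\bar h=n$, both statements hold for the correlations above up to an error $C_O\sqrt n\,e^{-n}$.
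\end{rem}

\section{Proofs}

Throughout, $\alpha=11/20$ and $\theta_L=e^{-aL/8}$. Since $L\ge128$,
\begin{equation}\label{EqFar}
\varpi_s(y)^{-1}\le\theta_L\br s^{-16}\qquad\text{for }|y|\ge L/4.
\end{equation}
In Sections \ref{SecPot} and \ref{SecDrift} the coupling $\lambda$ may be complex. Fields then take values in the complex span of $E_{\beta,n}$, and polynomial maps are extended holomorphically.

\subsection{The effective potential at second order}\label{SecPot}

At scale $s$ the field will have size at most of order $\br s^\alpha$. The following notion records the resulting power counting. Let $|\varphi|_{2,s}$ be defined as $|\varphi|_s$ with the norm $|\cdot|_2$ in place of $|\cdot|$, and let $\|\varphi\|_{2,s}^2=\int_\Lambda|\varphi|_{2,s}^2$.

Let $T=(T_s)_{s\ge0}$ be a family of translation equivariant polynomial maps from fields to fields. We say that $T$ has \emph{dimension} $\kappa$ if $T_s(\varphi)=\sum_{q\le10}T_s^{(q)}(\varphi,\dots,\varphi)$, where $T_s^{(q)}$ is $q$-linear and, for some positive measure $\pi_s$,
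\[
|T_s^{(q)}(\varphi_1,\dots,\varphi_q)(x)|\le\int\prod_{i=1}^q|\varphi_i|_s(x+y_i)\,\pi_s(dy),\qquad\int\varpi_s(\max_i|y_i|)\,\pi_s(dy)\lesssim\br s^{\kappa-q\alpha}.
\]
For matrix-valued $T$ we also require the first inequality with $|\cdot|_2$ on the left and $|\cdot|_{2,s}$ in any one factor on the right. If $N\ge1$ and $\|\varphi\|_s,\|\varphi'\|_s\le N\br s^\alpha$, it follows that
\begin{align}
|T_s(\varphi)(x)|&\lesssim N^{10}\br s^\kappa,\label{EqD1}\\
|T_s(\varphi)-T_s(\varphi')|(x)&\le N^{10}\int|\varphi-\varphi'|_s(x+y)\,\pi_s'(dy),\qquad\int\varpi_s\,d\pi_s'\lesssim\br s^{\kappa-\alpha},\label{EqD2}\\
\|DT_s(\varphi)H\|_{L^2}&\lesssim N^{10}\br s^{\kappa-\alpha}\|H\|_{2,s},\label{EqD3}
\end{align}
where $\pi'_s$ does not depend on $\varphi,\varphi'$. In the same way, each further derivative in a direction $\psi$ contributes a factor $\br s^{-\alpha}|\psi|_s$. By \eqref{EqJ}, if $T,T'$ have dimensions $\kappa,\kappa'$, and as long as the degrees stay at most $10$,
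\begin{equation}\label{EqComp}
DT\,\dot GT'\text{ has dimension }\kappa+\kappa'-\alpha-3,\qquad\tr(T\cdot\dot GT')\text{ has dimension }\kappa+\kappa'-3.
\end{equation}

For a polynomial $p$ on $E_{\beta,n}$, let $\Delta_Xp(M)=\E D^2p(M)[X,X]$. The Wick-ordered quartic term at scale $s$ and its gradient are
\[
p_s=e^{-G_s(0)\Delta_X/2}\,\tfrac14\tr(M^4),\qquad g_s(M)=M^3-G_s(0)\,\fa M.
\]
For $j=1,\dots,4$, and omitting $s$ from the notation, put
\[
q_j(M,M')=\frac1{j!}\,\E\tr\big(D^{j-1}g_s(M)[X_2,\dots,X_j]\;D^{j-1}g_s(M')[X_2,\dots,X_j]\big).
\]
Then $q_1=\tr(g_s(M)g_s(M'))$, $q_3=\tr(M\,\fb M')$, and $q_4$ is a bounded constant. Let $\Sigma_s=b\delta-(G^s)^3$. Define the densities
\begin{align*}
v_s^1(\varphi)(x)&=p_s(\varphi(x)),\\
v_s^2(\varphi)(x)&=\frac12\tr(\varphi\,\fb\Sigma_s\varphi)(x)-\frac12\sum_{j=1}^2\int G^s(y)^jq_j(\varphi(x),\varphi(x+y))\,dy,
\end{align*}
where $y$ runs over $\eps\Z^3$. Let $v_s=\lambda v_s^1+\lambda^2v_s^2$ and $V_s=\int_\Lambda v_s$. Then $V_\infty$ differs from \eqref{EqV} by a constant per unit volume, which does not depend on $L$. From now on $V=V_\infty$. The gradient of $V_s$ is $F_s=\lambda F_s^1+\lambda^2F_s^2$, where $F_s^1(\varphi)=g_s(\varphi)$ and
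\begin{multline*}
F_s^2(\varphi)(x)=\fb\Sigma_s\varphi(x)-\int G^s(y)\,Dg_s(\varphi(x))[g_s(\varphi(x+y))]\,dy\\
-\frac12\int G^s(y)^2\,\E D^2g_s(\varphi(x))\big[X,Dg_s(\varphi(x+y))[X]\big]\,dy.
\end{multline*}
The maps $v_s$ and $F_s$ do not depend on $L$. Let $\cL$ be the generator of $(s,Z_s)$, that is $\cL T_s=\partial_sT_s+\frac12\E D^2T_s[\zeta,\zeta]$, where $\zeta$ is Gaussian with
\[
\E[\zeta(x)\otimes\zeta(x+y)]=(\dot G_s+\Theta_s)(y)\,\E[X\otimes X],\qquad\Theta_s(y)=\sum_{k\in\Z^3\setminus\{0\}}\dot G_s(y+kL).
\]
The defect in Polchinski's equation is $\cH_s=\cL F_s-DF_s\,\dot G_sF_s$.

\begin{lemma}\label{LemPot}
Uniformly in $|\lambda|\le1$, $\lambda^{-1}F$ has dimension $3\alpha$. One can write
\[
\cL v_s-\tfrac12\tr(F_s\cdot\dot G_sF_s)=\lambda^2\gamma_s+U_s+U_s^L,\qquad\cH_s=\cH_s^\infty+\cH_s^L,
\]
where $\gamma_s$ is a constant and $\gamma,U,\cH^\infty$ do not depend on $L$. The maps $\lambda^{-1}U$ and $\lambda^{-1}\cH^\infty$ have dimensions $8\alpha-5$ and $7\alpha-5$. The maps $(\lambda\theta_L)^{-1}U^L$ and $(\lambda\theta_L)^{-1}\cH^L$ have dimension $-2$.
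\end{lemma}

\begin{proof}
Since $G_s(0)\lesssim\br s^{2\alpha}$, $F^1$ has dimension $3\alpha$. Next,
\[
\Sigma_s\varphi(x)=\Big(b-\int(G^s)^3\Big)\varphi(x)+\int G^s(y)^3(\varphi(x)-\varphi(x+y))\,dy.
\]
Write the last difference as a sum of gradients along a shortest path. By Lemma \ref{LemKernels}, $\Sigma_s$ is then dominated by a measure of weighted mass $\lesssim1+\log\br s\lesssim\br s^{4\alpha-2}$. By \eqref{EqG}, the other two terms of $F^2$ have dimensions $5\alpha-2$ and $3\alpha-1$. So $F^2$ has dimension $5\alpha-2\le3\alpha$.

We have $\partial_sp_s=-\frac12\dot G_s(0)\Delta_Xp_s$, and similarly for $q_j$ in each of its arguments. Therefore $\cL v_s^1=e_s^1:=\frac12\Theta_s(0)\Delta_Xp_s$ and, for $j\le3$,
\[
\cL\,q_j(\varphi(x),\varphi(x+y))=(j+1)(\dot G_s+\Theta_s)(y)\,q_{j+1}+\Theta_s(0)\,q_j',
\]
where $q_j'$ is half the sum of $\Delta_X$ applied to each argument of $q_j$. Note that $q_3'=0$. Since $\partial_s(G^s)^j=-j(G^s)^{j-1}\dot G_s$, the terms with $\dot G_sq_2$ and with $\dot G_sq_3$ cancel, and
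\[
\cL v_s^2=\tfrac12\tr(F_s^1\cdot\dot G_sF_s^1)+\gamma_s+e_s^2,\qquad\gamma_s=2q_4\,(\Sigma_s\dot G_s)(0),
\]
\[
e_s^2=2q_4\,(\Sigma_s\Theta_s)(0)-\frac12\sum_{j=1}^2\int G^s(y)^j\big((j+1)\Theta_s(y)\,q_{j+1}+\Theta_s(0)\,q_j'\big)dy.
\]
This gives the first identity, with $U^L=\lambda e^1+\lambda^2e^2$ and
\[
U=-\frac{\lambda^3}2\big(\tr(F^1\cdot\dot GF^2)+\tr(F^2\cdot\dot GF^1)\big)-\frac{\lambda^4}2\tr(F^2\cdot\dot GF^2).
\]
Integrating over $\Lambda$ and taking the gradient gives the second, with $\cH^L=\nabla\int_\Lambda U^L$ and
\[
\cH^\infty=-\lambda^3(DF^1\dot GF^2+DF^2\dot GF^1)-\lambda^4DF^2\dot GF^2.
\]
The dimensions of $U$ and $\cH^\infty$ follow from \eqref{EqComp}. By \eqref{EqJ} and \eqref{EqFar},
\[
|\Theta_s|_s(y)\lesssim\varpi_s(y)\sum_{k\ne0}\varpi_s(kL)^{-1}\lesssim\theta_L\br s^{-16}\varpi_s(y).
\]
Lemma \ref{LemKernels} holds with the weight $\varpi_s^2$, so this gives the bounds on $U^L$ and $\cH^L$.
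\end{proof}

The important exponent is $7\alpha-5=-23/20<-1$: the defect $\cH_s$ is integrable in $s$, uniformly in $\eps$.

\subsection{Construction of a drift}\label{SecDrift}

For $j\ge0$, let $s_j=2^j-1$ and
\[
N_j=\sup_{s_j\le s\le s_{j+1}}\br s^{-\alpha}\|Z_s\|_s,\qquad\widehat N_j=2^{-j\alpha}\sup_x|P_{4^{-j}}Z_\infty(x)|.
\]

\begin{lemma}\label{LemN}
For $p\ge\max(n,120)$, $\E[N_j^p+\widehat N_j^p]\le L^3\big(C\sqrt{p/n}\;2^{-j/40}\big)^p$.
\end{lemma}

\begin{proof}
Let $t=4^{-j-2}$. For $s\le s_{j+1}$ we can write $Z_s=P_t\widetilde Z_s$, where $\widetilde Z$ is the martingale defined like $Z$ with $P_{1/(2r^2)-t}$ in place of $P_{1/(2r^2)}$. Here $1/(2r^2)-t\ge1/(4r^2)$. So by \eqref{EqHeat}, $\widetilde Z_s(x)$ has the law of a multiple of $X$, with coefficient $\lesssim2^{j/2}$. The periodizations of $P_t$ and $2^{-j}\nabla P_t$ have $L^1$ norm $\lesssim1$ and sup norm $\lesssim2^{3j}$. By Hölder's inequality, for $s_j\le s\le s_{j+1}$,
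\[
\|Z_s\|_s^p\le C^p2^{3j}\int_\Lambda|\widetilde Z_s(x)|^pdx.
\]
We conclude by Doob's inequality and \eqref{EqX}, since $\frac12+\frac3p-\alpha\le-\frac1{40}$. For $\widehat N_j$, factor out $P_{4^{-j}/2}$ in the same way.
\end{proof}

We introduce two parameters: a constant $A\ge10^4$, to be fixed later, and a threshold $K\ge K_0$, where $K_0$ is large depending on $A$. Implicit constants do not depend on $A$ or $K$. Until the end of Section \ref{SecTori} we assume
\begin{equation}\label{EqRange}
|\lambda|\le K^{-20},\qquad128\le L\le K^n,
\end{equation}
and we put $\sigma=|\lambda|K^{10}$, which is small. A quantity is \emph{negligible}, and is denoted $\negl$, if it is at most $K^{-(cA-C)n}$ for some absolute $c,C>0$. This class is stable under square roots and under multiplication by fixed powers of $n$, $L$ and $K$. Let
\[
\Xi=\sum_{j\ge0}2^{100j}\big(N_j^{100}\1_{\{N_j\ge K\}}+\widehat N_j^{100}\1_{\{\widehat N_j\ge K\}}\big).
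\]
Lemma \ref{LemN} with $p=An$ gives $\E\,\Xi\lesssim L^3K^{100}(C\sqrt A/K)^{An}$. Hence $\E\,\Xi$ is negligible.

We switch the drift off when the free field becomes large, and switch it on again at the next dyadic scale. Let $\tau_j$ be the first time $s\ge s_j$ at which $\|Z_s\|_s\ge K\br s^\alpha$, or $s_{j+1}$ if this is smaller. Let $\chi_s$ be the indicator of $\bigcup_j[s_j,\tau_j)$. Consider the system
\begin{equation}\label{EqFB}
\begin{gathered}
\Phi_s=Z_s+Y_s,\qquad Y_s=-\int_0^s\chi_r\,\dot G_r\big(F_r(\Phi_r)+R_r\big)dr,\\
R_s=\E_s\int_s^\infty\chi_r\big(\cH_r(\Phi_r)-DF_r(\Phi_r)\,\dot G_rR_r\big)dr.
\end{gathered}
\end{equation}

\begin{lemma}\label{LemFB}
The system \eqref{EqFB} has an adapted solution such that, almost surely, $\|Y_s\|_s\le1$ and $|R_s(x)|\le1$ for all $s,x$. For these uniform norms it depends holomorphically on $\lambda$ in $\{|\lambda|<K^{-20}\}$. It takes values in $E_{\beta,n}$ for real $\lambda$, and the law of $(Z,Y,R,\chi)$ is translation invariant.
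\end{lemma}

\begin{proof}
Let $\mathsf y$ and $\mathsf r$ be the essential suprema of $\sup_s\|Y_s\|_s$ and $\sup_{s,x}|R_s(x)|$. Suppose that both are at most $1$. When $\chi_r=1$, we have $\|\Phi_r\|_r\le2K\br r^\alpha$. By \eqref{EqJ} and Lemma \ref{LemPot}, the integrand for $Y$ has $\|\cdot\|_r$ norm $\lesssim\sigma\br r^{3\alpha-3}+\mathsf r\br r^{-3}$. The integrand for $R$ has sup norm $\lesssim\sigma\br r^{7\alpha-5}+\sigma\mathsf r\br r^{2\alpha-3}$. All the exponents are below $-1$, and $\|\cdot\|_s\le\|\cdot\|_r$ for $r\le s$. So the right-hand sides of \eqref{EqFB} have norms $\lesssim\sigma+\mathsf r$ and $\lesssim\sigma$.

By \eqref{EqD2}, their Lipschitz constants are $\lesssim\sigma$, except that the first has Lipschitz constant $\lesssim1$ in $R$. For a large absolute $C_1$ and small $\sigma$, we thus have a contraction of the unit ball of the norm $\mathsf y+C_1\mathsf r$. The Picard iterates started from $0$ are polynomials in $\lambda$, have the other stated properties, and converge uniformly.
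\end{proof}

For real $\lambda$ we put
\[
u_s=-\chi_sJ_s\big(F_s(\Phi_s)+R_s\big),\qquad\text{so that }Y_s=I_s(u).
\]
At fixed $\eps,n,L$, the coefficients of the polynomials $V_s$ are bounded in $s$ and have integrable derivatives, and $\sup_{s,x}|Z_s(x)|$ has all moments. Thus $u$ is a drift, and the stochastic integrals below are martingales.

\subsection{Quadratic growth around the drift}

\begin{prop}\label{PropConvex}
Assume \eqref{EqRange} and $\lambda\ge0$. For every drift $w$,
\[
\cF(u+w)-\cF(u)\ge c\,\E\|I_\infty(w)\|_{L^2}^2-\negl.
\]
\end{prop}

\begin{proof}
Let $H_s=I_s(w)$, $H=H_\infty$ and $Q_s=DF_s(\Phi_s)$. The operator $Q_s$ is symmetric. Since $V$ is quartic,
\begin{equation}\label{EqExpand}
\cF(u+w)-\cF(u)=\mathrm I+\tfrac12\,\mathrm{II}+\lambda\,\E(\Phi_\infty,H^3)+\tfrac\lambda4\,\E\|H\|_{L^4}^4,
\end{equation}
where
\[
\mathrm I=\E\Big[(F_\infty(\Phi_\infty),H)+\int_0^\infty(u_s,w_s)ds\Big],\qquad\mathrm{II}=\E\Big[(H,Q_\infty H)+\int_0^\infty\|w_s\|_{L^2}^2ds\Big].
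\]
Adapting the change of variables of \cite{BG20}, we set
\[
l_s=w_s+\chi_sJ_sQ_sH_s,\qquad\|l\|^2=\int_0^\infty\|l_s\|_{L^2}^2ds.
\]

\emph{Step 1: bounds on $H$.} We have $\dot H_s=J_sl_s-\chi_s\dot G_sQ_sH_s$. By \eqref{EqJ} and \eqref{EqD3},
\[
\|\dot H_s\|_{2,s}\lesssim\br s^{-3/2}\|l_s\|_{L^2}+\sigma\br s^{-19/10}\|H_s\|_{2,s}.
\]
The norms $\|\cdot\|_{2,s}$ decrease with $s$, so Grönwall's lemma gives
\begin{equation}\label{EqH1}
\sup_s\|H_s\|_{2,s}\lesssim\|l\|,\qquad\|\dot H_s\|_{2,s}\lesssim\br s^{-3/2}\|l_s\|_{L^2}+\br s^{-19/10}\|l\|.
\end{equation}
Integrating the second bound over $[s,\infty)$, and over $[0,s]$ with the weight $\br r$, we obtain
\[
\|H-H_s\|_{L^2}+\br s^{-1}\|\nabla H_s\|_{L^2}\lesssim\br s^{-9/10}\|l\|.
\]
Hence, for all $s$ and $y$,
\begin{equation}\label{EqH2}
\|H_s\|_{2,s}\lesssim\|H\|_{L^2}+\br s^{-9/10}\|l\|,\qquad\|H(\cdot+y)-H\|_{L^2}\lesssim(1+\br s|y|)\br s^{-9/10}\|l\|.
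\end{equation}

\emph{Step 2: the linear term.} Since $w$ is adapted, $\mathrm I=\E\int_0^\infty(\varrho_s,\dot H_s)ds$ with
\[
\varrho_s=\E_sF_\infty(\Phi_\infty)-\chi_s(F_s(\Phi_s)+R_s).
\]
By Itô's formula, the drift of $F_s(\Phi_s)$ is $\chi_s(\cH_s-DF_s\dot G_sR_s)+(1-\chi_s)\cL F_s$, evaluated at $\Phi_s$. The equation for $R$ then gives
\[
\varrho_s=(1-\chi_s)(F_s(\Phi_s)+R_s)+\E_s\int_s^\infty(1-\chi_r)\cL F_r(\Phi_r)dr.
\]
If $\chi_r=0$ and $s_j\le r<s_{j+1}$, then $N_j\ge K$. Both $F$ and $\cL F=\cH+DF\dot GF$ have dimension $2$. By \eqref{EqD1} and Jensen's inequality, $\E\|\varrho_s\|_{L^2}^2\lesssim L^3\E\,\Xi$ uniformly in $s$. With \eqref{EqH1}, this yields
\begin{equation}\label{EqI}
|\mathrm I|\lesssim(L^3\E\,\Xi)^{1/2}(\E\|l\|^2)^{1/2},\qquad\text{so that}\qquad|\mathrm I|\le\tfrac18\E\|l\|^2+\negl.
\end{equation}

\emph{Step 3: the quadratic term.} Differentiating the definition of $\cH$ gives
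\[
D\cH_s=\cL DF_s-D^2F_s[\dot G_sF_s,\cdot\,]-DF_s\dot G_sDF_s.
\]
So when $\chi_s=1$, the drift of $Q_s$ is $Q_s\dot G_sQ_s+\mathcal E_s$, where
\[
\mathcal E_s=D\cH_s(\Phi_s)-D^2F_s(\Phi_s)[\dot G_sR_s,\cdot\,].
\]
Let $\cQ_s=(H_s,Q_sH_s)$. When $\chi_s=1$, the drift of $\cQ_s$ plus $\|w_s\|_{L^2}^2$ equals
\[
\|w_s\|_{L^2}^2+2(J_sw_s,Q_sH_s)+\|J_sQ_sH_s\|_{L^2}^2+(H_s,\mathcal E_sH_s)=\|l_s\|_{L^2}^2+(H_s,\mathcal E_sH_s).
\]
By \eqref{EqD3} and \eqref{EqH1}, the last term is $\lesssim\sigma\br s^{6\alpha-5}\|l\|^2$ in absolute value, and this is integrable in $s$. When $\chi_s=0$, we simply have $w_s=l_s$.

Put $\cQ_j^-=\cQ_{s_j}\1_{\{\tau_j>s_j\}}$ and $\cQ_j^+=\cQ_{\tau_j}\1_{\{\tau_j>s_j\}}$. Then $\cQ_0^-=0$. Almost surely $N_j<K$ for large $j$, so $\cQ_j^-\to\cQ_\infty$ in $L^1$ by dominated convergence. Apply Itô's formula on each $[s_j,\tau_j]$ and sum over $j$. We get
\[
\mathrm{II}\ge(1-C\sigma)\E\|l\|^2-\E\sum_{j\ge0}|\cQ_{j+1}^--\cQ_j^+|.
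\]
If $N_j<K$, then $\cQ_{j+1}^-=\cQ_j^+$. In any case, each of these two variables is either $0$ or the value of $\cQ_s$ at a time $s\in[s_j,s_{j+1}]$ at which $\|Z_s\|_s\le K\br s^\alpha$. By \eqref{EqD3} and \eqref{EqH2},
\[
|\cQ_{j+1}^--\cQ_j^+|\lesssim\sigma\,2^{2\alpha j}\big(\|H\|_{L^2}^2+2^{-9j/5}\|l\|^2\big)\1_{\{N_j\ge K\}}.
\]
As $2\alpha<9/5$, the terms with $\|l\|^2$ sum to $\lesssim\sigma\|l\|^2$. For the others we use $\sigma=\lambda K^{10}$, $\|H\|_{L^2}\le L^{3/4}\|H\|_{L^4}$ and Young's inequality. The result is
\begin{equation}\label{EqII}
\mathrm{II}\ge(1-C\sigma)\E\|l\|^2-\tfrac\lambda4\E\|H\|_{L^4}^4-C\lambda K^{20}L^3\,\E\,\Xi.
\end{equation}

\emph{Step 4: the cubic term.} With $t_j=4^{-j}$, the identity operator equals $P_1+\sum_{j\ge1}P_{t_j}(1-P_{3t_j})$. Hence
\[
|(\Phi_\infty,H^3)|\le(1+\widehat N_0)\|H^3\|_{L^1}+\sum_{j\ge1}2^{j\alpha}\widehat N_j\|(1-P_{3t_j})H^3\|_{L^1}.
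\]
Hölder's inequality gives $\|H^3\|_{L^1}\le\|H\|_{L^2}\|H\|_{L^4}^2$ and
\[
\|H^3(\cdot+y)-H^3\|_{L^1}\le3\|H(\cdot+y)-H\|_{L^2}\|H\|_{L^4}^2.
\]
Since $\int P_t=e^{-t}$, we deduce from \eqref{EqHeat} and from \eqref{EqH2} at $s=s_j$ that
\[
\|(1-P_{3t_j})H^3\|_{L^1}\lesssim\|H\|_{L^4}^2\min\big(2^{-9j/10}\|l\|,\,\|H\|_{L^2}\big).
\]
We use the first bound when $\widehat N_j<K$ and the second otherwise. As $\alpha<9/10$,
\[
|(\Phi_\infty,H^3)|\lesssim K\|l\|\,\|H\|_{L^4}^2+\Xi^{1/4}L^{3/4}\|H\|_{L^4}^3.
\]
By Young's inequality,
\begin{equation}\label{EqIII}
\lambda\,\E|(\Phi_\infty,H^3)|\le\tfrac\lambda8\E\|H\|_{L^4}^4+C\lambda K^2\,\E\|l\|^2+C\lambda L^3\,\E\,\Xi.
\end{equation}

Insert \eqref{EqI}, \eqref{EqII} and \eqref{EqIII} in \eqref{EqExpand}. The quartic terms cancel, and what remains is at least $\frac14\E\|l\|^2-\negl$. We conclude by \eqref{EqH1}.
\end{proof}

\begin{cor}\label{CorTV}
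Assume \eqref{EqRange} and $\lambda\ge0$. Then $\cF(u)-\cF_*$ is negligible, and so is the total variation distance between $\br\cdot_L$ and the law of $\Phi_\infty$. For $A$ large, for $z\in\R$ and for $M\in E_{\beta,n}$ with $|M|_2=1$,
\begin{equation}\label{EqPsi}
\psi_L(z):=L^{-3}\log\big\langle e^{n^2z(M,\Phi)}\big\rangle_L\lesssim n^2(1+z^2).
\end{equation}
\end{cor}

\begin{proof}
The first two claims follow from Proposition \ref{PropConvex}, Theorem \ref{ThmBD} and Pinsker's inequality. For the third, apply Theorem \ref{ThmBD} to $V-z(M,\cdot)$. Since $\E Z_\infty=0$ and $|Y_\infty|\le1$,
\[
\cF(u+w)-z\,\E(M,\Phi_\infty+H)\ge\cF_*-\negl+c\,\E\|H\|_{L^2}^2-|z|L^3-|z|L^{3/2}\E\|H\|_{L^2}.
\]
The right-hand side is at least $\cF_*-CL^3(1+z^2)$.
\end{proof}

\subsection{Comparison of two tori}\label{SecTori}

Let $\eta(L)=8\log\cZ_L-\log\cZ_{2L}$. This quantity is not affected by adding a constant per unit volume to $V$.

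\begin{prop}\label{PropEta}
If $\lambda\ge0$ and \eqref{EqRange} holds for both $L$ and $2L$, then $\eta(L)\le Cn^2L^3\theta_L+\negl$.
\end{prop}

\begin{proof}
Primes refer to the torus of side $2L$. We take for $B$ the periodic extension of the restriction of $B'$ to $[-L/2,L/2)^3$. The rest of $B'$ is independent of $B$, so both systems \eqref{EqFB} hold in the filtration of $B'$.

\emph{Step 1: the free fields.} We claim that
\begin{equation}\label{EqZZ}
\E|Z_s-Z_s'|_s(y)\lesssim\theta_L\min\big(\varpi_s(y),\,\br s^{1/2}\varpi_0(y)\big).
\end{equation}
All the matrices involved have the law of a multiple of $X$, so it is enough to bound variances. For $|y|\ge L/4$, use $\E|Z_s|_s(y)+\E|Z'_s|_s(y)\lesssim\br s^{1/2}$ and \eqref{EqFar}. For $|y|<L/4$, only the part of $J_r$ supported in $\{|x|\ge L/4\}$ contributes to the difference. By \eqref{EqJ} and \eqref{EqFar}, the periodization of this part has sup norm $\lesssim\br r^{3/2}$ and $L^1$ norm $\lesssim\theta_L^2\br r^{-32-3/2}$. The same holds for $\br s^{-1}\nabla J_r$ when $r\le s$. The variances are therefore $\lesssim\theta_L^2$.

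\emph{Step 2: the drifts.} Consider the finite quantities
\[
\cD_Y=\sup_{s,y}\frac{\E|Y_s-Y_s'|_s(y)}{\varpi_0(y)},\qquad\cD_R=\sup_{s,y}\frac{\E|R_s-R_s'|(y)}{\varpi_0(y)}.
\]
We subtract the two systems and examine the integrands at scale $r$. The event $\chi_r\ne\chi_r'$ has negligible probability, and the integrands are always $\lesssim\br r^{7\alpha-5}$. The terms $\cH^L$ and $\cH^{2L}$ contribute $\lesssim\theta_L$ in total. When $\chi_r=\chi_r'=1$, we apply \eqref{EqJ} and \eqref{EqD2} to the other terms, together with $\varpi_0\le\varpi_r$ and
\[
\E|\Phi_r-\Phi_r'|_r(y)\lesssim(\theta_L+\cD_Y)\br r^\alpha\varpi_0(y).
\]
The powers of $\br r$ are those in the proof of Lemma \ref{LemFB}. We obtain
\[
\cD_Y\lesssim\sigma\cD_Y+\cD_R+\theta_L+\negl,\qquad\cD_R\lesssim\sigma(\cD_Y+\cD_R)+\theta_L+\negl.
\]
Hence $\cD_Y+\cD_R\lesssim\theta_L+\negl$. Using the other bound in \eqref{EqZZ}, we get
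\begin{equation}\label{EqPP}
\E|\Phi_s-\Phi_s'|_s(y)\lesssim(\theta_L+\negl)\,\varpi_s(y).
\end{equation}

\emph{Step 3: the free energies.} Itô's formula for $V_s(\Phi_s)$ gives
\[
\cF(u)=V_0(0)+\E\int_0^\infty\Big(\cL V_s-\frac12(F_s,\dot G_sF_s)+\frac12\|u_s+J_sF_s\|_{L^2}^2\Big)ds,
\]
where all the maps are evaluated at $\Phi_s$. By Lemma \ref{LemPot} and translation invariance, $L^{-3}\cF(u)$ equals $v_0(0)+\lambda^2\int_0^\infty\gamma_sds$, which does not depend on $L$, plus
\[
\E\int_0^\infty\Big(U_s+U_s^L+\frac{\chi_s}2\tr(R_s\cdot\dot G_sR_s)+\frac{1-\chi_s}2\tr(F_s\cdot\dot G_sF_s)\Big)(0)\,ds.
\]
We compare this with its primed version. The intervals $[s_j,s_{j+1})$ for which $\max(N_j,N_j')\ge K$ contribute $\lesssim\E[\Xi+\Xi']$, by \eqref{EqD1}. On the other intervals $\chi_s=\chi_s'=1$. There the terms $U^L,U^{2L}$ contribute $\lesssim\theta_L$, and the difference of the $R$ terms contributes $\lesssim\cD_R$.

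The term $U_s$ has no integrable bound, but its difference does. By \eqref{EqD2} and \eqref{EqPP}, this difference contributes $\lesssim(\theta_L+\negl)\int\br s^{7\alpha-5}ds$. With Corollary \ref{CorTV}, we conclude that
\begin{equation}\label{EqFF}
|L^{-3}\cF_*-(2L)^{-3}\cF_*'|\lesssim\theta_L+\negl.
\end{equation}

Finally, $\log\cZ_L=\log\cZ_L^0-n^2\cF_*$, where $\cZ_L^0$ is the partition function for $\lambda=0$. The random walk loop expansion of $\log\det(1-\Delta)$ gives
\[
L^{-3}\log\cZ_L^0=C(\eps,\beta,n)+\frac{\dim E_{\beta,n}}2\int_0^\infty\sum_{k\ne0}P_t(kL)\,\frac{dt}t.
\]
The last term is $\lesssim n^2\theta_L$, by \eqref{EqHeat} with $s=t^{-1/2}$ and \eqref{EqFar}. Together with \eqref{EqFF}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{ThmGap}}

In a coordinate direction, the transfer operator $\sT$ of \eqref{EqMeasure} is a Gaussian convolution, multiplied on both sides by the same positive function. It is positive semidefinite and trace class, and has a positive kernel. The partition function is the trace of a power of $\sT$. The following finite size criterion is a form of that of \cite{OAI26,Gr26}. It is proved in Appendix A.

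\begin{lemma}\label{LemDouble}
We have $\eta(L)\ge0$. If $\eta(L)\le1/2000$, the following holds.
\begin{enumerate}
\item $\eta(2L)\le2000\,\eta(L)^2$.
\item For the cross-section $L\times L$, the two largest eigenvalues of $\sT$ satisfy $(t_1/t_0)^{L/\eps}\le2\eta(L)$.
\item Consider $\br\cdot_{2L}$, $\br\cdot_{4L}$ and the stationary measure on an infinite cylinder of cross-section $2L\times2L$. Their marginals on a cube of side $L$ differ by $\lesssim\eta(L)$ in total variation.
\end{enumerate}
\end{lemma}

Take $A$ so large that the negligible term in Proposition \ref{PropEta} is at most $K^{-n}$. Let $\sm=a/16$, and let $L_1$ be the least power of two that is at least $L_*n$. If the absolute constant $L_*$ is large, then $Cn^2L_1^3\theta_{L_1}\le e^{-\sm L_1}/4000$. If then $K_0$ is large, we have $2L_1\le K_0^n$ and $K_0^{-n}\le e^{-\sm L_1}/4000$ for all $n\ge1$. Let $\lambda\le K_0^{-20}$. Proposition \ref{PropEta} and repeated use of Lemma \ref{LemDouble} (1) give
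\begin{equation}\label{EqEta}
\eta(L)\le e^{-\sm L}/2000\qquad\text{for every power of two }L\ge L_1.
\end{equation}
By Lemma \ref{LemDouble} (3), the limit $\br\cdot$ exists, and the cylinder measures converge to it as well. More precisely, for $L\ge L_1$,
\begin{equation}\label{EqInf}
\text{on a cube of side }L,\quad\br\cdot_{2L}\text{ and }\br\cdot\text{ differ by }\lesssim e^{-\sm L}\text{ in total variation.}
\end{equation}

On a cylinder, the slices of the field form a stationary reversible Markov chain. Its transition operator is unitarily equivalent to $\sT/t_0$. By Lemma \ref{LemDouble} (2), it has norm at most $e^{-\sm\eps}$ on centered functions. Conditioning $O$ and $O'$ on the slices $x_1=0$ and $x_1=\ell$ gives \eqref{EqGap} on the cylinder. Let $L\to\infty$ for bounded local $O,O'$, and conclude by density.

It remains to bound the moments. Let $\cZ_L(z)$ be the partition function with the external field of \eqref{EqPsi}. Since $\Tr(S^2)\le(\Tr S)^2$ for a positive operator $S$, the quantity $L^{-3}\log\cZ_L(z)$ does not increase when $L$ is doubled. By \eqref{EqEta}, $L^{-3}\log\cZ_L\ge L_1^{-3}\log\cZ_{L_1}-1$. Thus $\psi_L(z)\le\psi_{L_1}(z)+1\lesssim n^2(1+z^2)$ for all $L\ge L_1$.

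The measure \eqref{EqMeasure} is reflection positive with respect to the planes bisecting edges. So the chessboard estimate \cite{FILS78} holds: for nonnegative functions $\mathsf g_x$,
\[
\Big\langle\prod_{x\in\Lambda}\mathsf g_x(\Phi(x))\Big\rangle_L\le\prod_{x\in\Lambda}\Big\langle\prod_{y\in\Lambda}\mathsf g_x(\Phi(y))\Big\rangle_L^{1/\operatorname{Card}\Lambda}.
\]
As $\psi_L(0)=0$, we get
\[
\log\big\langle e^{n^2\tr(M\Phi(f))}\big\rangle_L\le\int_\Lambda\psi_L(f(x))\,dx\lesssim n^2\int_\Lambda\1_{\{f\ne0\}}(1+f^2)\,dx.
\]
Let $M$ run over an orthonormal basis, and use $\dim E_{\beta,n}\le2n^2$ and $|\cdot|\le\sqrt{2n}\,|\cdot|_2$. For $f$ supported in a unit cube and $q\ge1$, this gives
\begin{equation}\label{EqMom}
\big\langle|\Phi(f)|^q\big\rangle_L^{1/q}\le C_q\,n^{3/2}\sup|f|,
\end{equation}
uniformly in $\eps$, $\lambda$ and $L\ge L_1$. The bound passes to $L=\infty$. Summing over unit cubes, we bound all moments by a continuous seminorm on $\mathcal S(\R^3)$. This gives tightness, and convergence of moments along convergent subsequences. Translation invariance, reflection positivity and \eqref{EqGap} pass to the limit on bounded continuous cylinder functions, and extend by density. \qed

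\subsection{Proof of Theorem \ref{ThmTopo}}

Let $W(\lambda)=n^{2m-2}\Cum(O_1,\dots,O_m)$ under $\br\cdot$.

\emph{Step 1: the Taylor coefficients at fixed $\eps$ and $n$.} By \eqref{EqMom} applied to the indicator of a site, $\Phi(x)$ has moments bounded uniformly in $L$ and $\lambda$. For a polynomial $O$, integration by parts gives
\[
\br{\Phi(x)O}_L=\int G(x-y)\big\langle n^{-2}\nabla O(y)-F_\infty(\Phi)(y)\,O\big\rangle_L\,dy.
\]
Iterating this identity expands the moments in powers of $\lambda$. Since $\int G=1$, the remainders are uniform in $L$. So $W$ has an asymptotic expansion $\sum_kc_k(n)\lambda^k$ as $\lambda\downarrow0$, whose coefficients are the limits of the Feynman coefficients on the tori.

By \eqref{EqWick}, a ribbon graph contributes $w_\beta(\rho)n^{\chi(\rho)}$ times its integral. The weights are multiplicative over components, so the cumulant retains the connected graphs. The first counterterm in \eqref{EqV} is Wick ordering, and it removes the loops at internal vertices. Contracting three edges between two internal vertices produces
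\[
\frac{n^2\lambda^2}2\iint G(x-y)^3\tr(\varphi(x)\,\fb\varphi(y))\,dx\,dy,
\]
by \eqref{EqX} and the formula for $q_3$. The second counterterm is this expression with $-b\delta$ in place of $G^3$. Distinct triple edges have no vertex in common, so this replacement is made independently for each of them. Hence
\[
c_k(n)=\sum_{h=0}^{k+|\nu|/2}c_{k,h}\,n^{-h},
\]
with $c_{k,h}$ as in \eqref{EqW}. The bound on $h$ comes from Euler's formula: there are $m+k$ vertices, $2k+|\nu|/2$ edges and at least one boundary cycle.

\emph{Step 2: holomorphic approximations.} Fix $n_0\ge|\nu|$ such that the supports of the $f_i$ lie in a cube of side $K_0^{n_0}/4$, and let $n\ge n_0$. For $K\ge K_0$, let $L$ be the largest power of two that is at most $K^n$. The cumulant is a polynomial in the moments. Define $W^K(\lambda)$ as $W(\lambda)$, but with the moments computed for the field $\Phi_\infty=Z_\infty+Y_\infty$ of Lemma \ref{LemFB}.

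This function is holomorphic for $|\lambda|<K^{-20}$. By \eqref{EqX} and $|Y_\infty|\le1$, it is bounded by $C_On^{2m-2}$. For $\lambda\ge0$, we compare the moments by means of Corollary \ref{CorTV}, \eqref{EqInf}, \eqref{EqMom} and the Cauchy--Schwarz inequality. Note that $e^{-\sm L/2}\le K^{-An}$ if $K_0$ is large. With $\Gamma_n=C_On^{C_O}$, we get
\begin{equation}\label{EqWK}
|W^K|\le\Gamma_n,\qquad|W(\lambda)-W^K(\lambda)|\le\Gamma_nK^{-(cA-C)n}\quad\text{for }0\le\lambda<K^{-20}.
\end{equation}
The constants $c,C$ in the exponent do not depend on the observables.

\emph{Step 3: bounds on the Taylor expansion.} We argue as in the Ramis--Sibuya theorem \cite{RS89}. Let $r_0=K_0^{-20}\le1/8$ and $r_j=2^{-j}r_0$, and let $W_j$ be $W^K$ for $K=r_j^{-1/20}$. Let $\vartheta\in(0,1)$ be a lower bound for the harmonic measure of the slit $[0,1)$ in the unit disk, seen from the points of modulus at most $1/2$. We make the final choice of $A$, such that $cA-C\ge60/\vartheta$ in \eqref{EqWK}.

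The difference $d_j=W_{j+1}-W_j$ is bounded by $2\Gamma_n$ on the disk of radius $r_{j+1}$, and by $2\Gamma_nr_j^{3n/\vartheta}$ on $[0,r_{j+1})$. By the two-constants theorem,
\[
|d_j(\lambda)|\le2\Gamma_nr_j^{3n}\le2\Gamma_nr_j^nr_{j+2}^n\qquad\text{for }|\lambda|\le r_{j+2}.
\]
By Cauchy's estimates, the Taylor coefficients of $d_j$ of order $k<n$ are at most $2\Gamma_nr_j^n$. So those of $W_j$ converge as $j\to\infty$, to limits $\tilde c_k$ with $|\tilde c_k|\lesssim\Gamma_nr_0^{-k}$.

Let $0<\lambda\le r_2$, and choose $i\ge0$ with $r_{i+3}<\lambda\le r_{i+2}$. We compare $W(\lambda)$ with $\sum_{k<n}\tilde c_k\lambda^k$ through $W_i=W_0+\sum_{j<i}d_j$. There are four errors.
\begin{itemize}
\item The difference $W(\lambda)-W_i(\lambda)$ is at most $\Gamma_nr_i^n$.
\item The Taylor remainder of order $n$ of $W_0$ is at most $2\Gamma_n(\lambda/r_0)^n$.
\item For $j<i$, that of $d_j$ is at most $4\Gamma_nr_j^n\lambda^n$.
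\item For $j\ge i$, the Taylor polynomial of $d_j$ of degree $n-1$ is at most $4\Gamma_nr_j^n$.
\end{itemize}
Since $r_i\le8\lambda\le\lambda/r_0$, their sum is $\lesssim\Gamma_n(\lambda/r_0)^n$. Letting $\lambda\downarrow0$ shows that $\tilde c_k=c_k(n)$. Thus, for $n\ge n_0$,
\begin{equation}\label{EqTaylor}
|c_k(n)|\lesssim\Gamma_nr_0^{-k}\quad(k<n),\qquad\Big|W(\lambda)-\sum_{k<n}c_k(n)\lambda^k\Big|\lesssim\Gamma_n(\lambda/r_0)^n.
\end{equation}

\emph{Step 4: from $\lambda$ to $1/n$.} We now interpolate in $n$, in the spirit of the polynomial method of \cite{CGTV24}. Let $k'=k+n_0$. Then $z^{k'}c_k(z)$ is a polynomial in $z$ of degree at most $k'$. Apply Lagrange's formula at the nodes $k',k'+1,\dots,2k'$. On the circle $|z|=k'$, the absolute values of the Lagrange polynomials sum to at most $(6k')^{k'}/k'!\le(6e)^{k'}$. So on this circle,
\[
|c_k(z)|\le(12e)^{k'}\max_{k'\le n\le2k'}|c_k(n)|\le C_OC_2^k,
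\]
by \eqref{EqTaylor}, with $C_2$ absolute. By Cauchy's estimates,
\begin{equation}\label{EqCkh}
|c_{k,h}|\le C_OC_2^k\,k'^h\le C_OC_2^k\,e^{k'}h!.
\end{equation}
Choose $\lambda_0=\min(r_0/10,1/(20C_2))$. Then the series \eqref{EqW} converges, and is bounded by $C_Oh!$.

For $n\ge n_0$, the difference in \eqref{EqTopo} equals
\[
\Big(W(\lambda)-\sum_{k<n}c_k(n)\lambda^k\Big)+\sum_{k<n}\lambda^k\sum_{h\ge\bar h}c_{k,h}n^{-h}-\sum_{k\ge n}\lambda^k\sum_{h<\bar h}c_{k,h}n^{-h}.
\]
The first term is at most $C_Oe^{-n}\le C_O\bar h!\,n^{-\bar h}$. In the other two, only $h\le k'$ contributes. We have $k'/n\le2$ in the second term and $k'/n\ge1$ in the third. In both cases, the sum of $(k'/n)^h$ over the relevant $h$ is at most
\[
2^{k'+1}(k'/n)^{\bar h}\le2(2e)^{k'}\,\bar h!\,n^{-\bar h}.
\]
Summing over $k$ by means of \eqref{EqCkh} gives \eqref{EqTopo}. For $n<n_0$, \eqref{EqTopo} follows from \eqref{EqMom} and from the inequalities $1\le e^n\bar h!\,n^{-\bar h}$ and $\sum_{h<\bar h}h!\,n^{-h}\le e^n\bar h!\,n^{-\bar h}$.

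All these bounds are uniform in $\eps$. By Appendix B each $c_{k,h}$ converges as $\eps\to0$, so by \eqref{EqCkh} $\cW_{h,\eps}\to\cW_{h,0}$. The moments converge along the subsequence defining a continuum limit. This gives the case $\eps=0$. \qed

\begin{proof}[Proof of Corollary \ref{CorMaster}]
By Theorem \ref{ThmTopo} with $m=1$ and $m=2$, the expectation of a normalized trace converges to $\cW_{0,0}$, and its variance is $O(n^{-2})$. For odd $q$ the expectation vanishes by symmetry. Positivity and cyclicity of the trace pass to the limit. Euclidean invariance follows from that of the amplitudes.

Apply \eqref{EqWK} with $K=K_0$ to $\tr(\Phi(f)^{2q})$, and let $n\to\infty$. By \eqref{EqX} and $|Y_\infty|\le1$, the moment of order $2q$ of the field smeared with $f$ is at most $C_f^{2q}$ under $\tau$, for every $q$. For a tracial state this implies boundedness.

Finally, at first order in $\lambda$ the two-point function is unchanged. In the four-point function the four half-edges are joined to the internal vertex. The planar ways to do so have total weight $4(\beta/2)^3$, which gives the last formula.
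\end{proof}

\section*{Appendix A: doubling of tori}

We prove Lemma \ref{LemDouble}. For $\mathbf k=(k_1,k_2,k_3)$, let $\cZ(\mathbf k)$ be the partition function on the torus with sides $k_iL$. Let $\mathbf k^i$ be obtained by doubling $k_i$, and let
\[
\delta_i(\mathbf k)=2\log\cZ(\mathbf k)-\log\cZ(\mathbf k^i).
\]
Let $t_0\ge t_1\ge\dots\ge0$ be the eigenvalues of the transfer operator in direction $i$. Let $(p_r)$ be the probability vector proportional to $(t_r^{k_iL/\eps})$. Then $\delta_i(\mathbf k)=-\log\sum p_r^2\ge0$. Since $p_0\ge\sum p_r^2$,
\begin{equation}\tag{A.1}\label{EqA1}
\sum_{r\ge1}(t_r/t_0)^{k_iL/\eps}=\frac{1-p_0}{p_0}\le e^{\delta_i(\mathbf k)}-1.
\end{equation}
Moreover $\sum p_r^2\le p_0^2+(1-p_0)^2$ and $\sum p_r^4\ge p_0^4$. So if $\delta_i(\mathbf k)\le1/4$,
\begin{equation}\tag{A.2}\label{EqA2}
\delta_i(\mathbf k^i)=\log\frac{(\sum p_r^2)^2}{\sum p_r^4}\le2(e^{\delta_i(\mathbf k)}-1)^2\le3\delta_i(\mathbf k)^2\le\delta_i(\mathbf k).
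\end{equation}
Doubling two sides in either order gives $2\delta_j(\mathbf k)+\delta_i(\mathbf k^j)=2\delta_i(\mathbf k)+\delta_j(\mathbf k^i)$. Hence
\begin{equation}\tag{A.3}\label{EqA3}
\delta_i(\mathbf k^j)\le2\delta_i(\mathbf k)+\delta_j(\mathbf k^i).
\end{equation}

Write $\eta=\eta(L)$. We have $\eta=4\delta_1(1,1,1)+2\delta_2(2,1,1)+\delta_3(2,2,1)\ge0$, and likewise for any order of the directions. We claim that if $\mathbf k\in\{1,2,4\}^3$ has $q$ entries equal to $4$ and $k_i\le2$, then $\delta_i(\mathbf k)\le3^q\eta$.

By \eqref{EqA2}, it is enough to treat $k_i=1$. For $q=0$ the claim follows from the formula for $\eta$. For $q\ge1$, write $\mathbf k$ as the doubling of an entry equal to $2$ and apply \eqref{EqA3}. Both terms on its right-hand side involve $q-1$ entries equal to $4$, so the claim follows by induction.

In particular $\delta_i(\mathbf k)\le9\eta$ whenever $k_i=1$. By \eqref{EqA2},
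\[
\eta(2L)=4\delta_1(2,2,2)+2\delta_2(4,2,2)+\delta_3(4,4,2)\le7\cdot3\cdot(9\eta)^2,
\]
which gives (1). Statement (2) is \eqref{EqA1} for $\mathbf k=(1,1,1)$.

For (3), fix a direction, and let the other two sides belong to $\{2L,4L\}$. Normalize $t_0=1$, and let $\Omega$ be the top eigenvector. Let $O$ depend on the field in a slab of width $L$, with $|O|\le1$. Inserting $O$ in the kernel of $\sT^{L/\eps}$ defines an operator $\widehat O$. Its kernel is dominated by that of $\sT^{L/\eps}$, so $\|\widehat O\|\le1$. If the side in the chosen direction is $\ell\ge2L$, the expectation of $O$ is
\[
\Tr(\widehat O\,\sT^{(\ell-L)/\eps})/\Tr(\sT^{\ell/\eps}).
\]
By \eqref{EqA1}, this is within $2(e^{9\eta}-1)$ of $(\Omega,\widehat O\Omega)$, the expectation on the infinite cylinder. Changing the three sides from $2L$ to $4L$ one at a time gives (3). \qed

\section*{Appendix B: the continuum limit of the amplitudes}

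We show that $\cA_\eps(\rho)$ converges for a graph $\rho$ without loops at internal vertices. We use the classical facts that $G(x)\lesssim e^{-c|x|}/\max(|x|,\eps)$, and that $G$ converges away from $0$ to the Green's function of $1-\Delta$ on $\R^3$.

Erase each triple edge with its two vertices, and concatenate the adjacent edges. In the resulting graph each edge carries either $G$, in which case we call it \emph{bare}, or a kernel
\[
G^{(j)}=G*\big((G^3-b\delta)*G\big)^{*j},\qquad j\ge1.
\]
Let $\operatorname{Re}p$ lie in the Brillouin zone, and let $|\operatorname{Im}p|$ be smaller than an absolute constant. The Fourier transform of $G$ is then $\lesssim(1+|p|)^{-2}$. That of $G^3-b\delta$ is $\int G(y)^3(e^{-ip\cdot y}-1)dy$. It is $\lesssim(1+|p|)^{1/2}$, and it converges as $\eps\to0$ by dominated convergence.

So the transform of $G^{(j)}$ is at most $C_j(1+|p|)^{-7/2}$, which is integrable. Shifting the contour gives $|G^{(j)}(x)|\le C_je^{-c|x|}$. Moreover $G^{(j)}$ converges uniformly to a rotation invariant function.

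Extend the integrand of $\cA_\eps(\rho)$ to a piecewise constant function of points in $\R^3$. It converges almost everywhere. It is dominated, uniformly in $\eps$, by a product of factors $e^{-c|x-y|}$ over all edges and $|x-y|^{-1}$ over bare edges, the external points being confined to a compact set.

By Weinberg's criterion \cite{We60}, such a product is locally integrable if every set of $v\ge2$ points spans fewer than $3(v-1)$ bare edges. Two internal vertices span at most two bare edges. As the graph is connected, $v\ge3$ internal vertices span at most $2v-1<3(v-1)$ edges. An external point adds at most one edge. So the criterion holds. Integrability at infinity follows from the exponential factors, since every internal vertex is connected to an external point.

By dominated convergence, $\cA_\eps(\rho)$ has a limit $\cA_0(\rho)$. It is given by the same integral with the limiting kernels, and is therefore Euclidean invariant. \qed

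\end{document}
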